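# Algebraic independence for Tate–Drinfeld modules of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Divide a Drinfeld module of rank $r-1$, defined over $\overline{\mathbb F_q(\theta)}$, by the lattice generated by a point $x$, at any place. We prove that $x$, the coefficients of the quotient and its normalised quasi-periods, which are $r^2-r+2$ numbers, generate a field of transcendence degree at least $r^2-r+1$. This bound is optimal. It settles the Mahler–Manin problem for these modules in every rank. In rank two it gives the analogue of Nesterenko's theorem, and of the algebraic independence of $\pi$ and $e^\pi$.

## 1. Results

Let $A=\mathbb F_q[\theta]$, $K=\mathbb F_q(\theta)$ and $\tau(X)=X^q$. Fix a place $v$ of $K$, finite or infinite. Let $\mathbb C_v\supset\bar K$ be a completed algebraic closure of $K_v$. Fix a Drinfeld module
$$\psi_\theta=\theta+\kappa_1\tau+\dots+\kappa_d\tau^d,\qquad \kappa_i\in\bar K,\quad \kappa_d=1,$$
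and put $r=d+1$. Every Drinfeld module over $\bar K$ is isomorphic to one of this form.

Call $x\in\mathbb C_v$ *escaping* if $|\psi_{\theta^k}(x)|\to\infty$. Then
$$e_x(X)=X\prod_{0\ne a\in A}\Big(1-\frac X{\psi_a(x)}\Big)=\sum_{n\ge0}e_n(x)X^{q^n}$$
is entire. The kernel of $e_x\psi_\theta$ contains that of $e_x$ with index $q^r$. Hence $e_x\psi_\theta=\phi^x_\theta e_x$ for a unique Drinfeld module
$$\phi^x_\theta=\theta+g_1(x)\tau+\dots+g_r(x)\tau^r,\qquad \Delta:=g_r\neq0 .$$
This is the *Tate–Drinfeld module*. If $v$ is finite and $\psi$ has good reduction, it is Drinfeld's Tate uniformisation [Dr].

Let $b_1,\dots,b_d$ be the standard row vectors of length $d$. Define further rows $b_n(t)\in\bar K[t]^d$ by
$$\sum_{i=1}^d\kappa_i^{q^n}b_{n+i}=(t-\theta^{q^n})b_n\qquad(n\ge1).\tag{1}$$
Let $\mathbf D(x,t)$ be the $r\times d$ matrix whose $i$-th row is
$$\sum_{n\ge0}e_n(x)^{q^i}\,b_{n+i}(t),$$
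and put $D(x)=\mathbf D(x,\theta)$. For $v=\infty$, this is the matrix of quasi-periods of $\phi^x$ on the lattice of $\psi$, divided by the period matrix of $\psi$; see (5).

**Theorem 1.** For every $\psi$, every place $v$ and every escaping $x\in\mathbb C_v$,
$$\operatorname{trdeg}_K K\big(x,\ g_1(x),\dots,g_r(x),\ D_{ij}(x)\ (1\le i,j\le d)\big)\ \ge\ r^2-r+1 .$$

There are $m:=r^2-r+2$ numbers in the list. Since $x$ can be algebraic, the bound is optimal.

**Corollary 2 (Mahler–Manin in every rank).** If $x\in\bar K$, then $g_1(x),\dots,g_r(x)$ are algebraically independent, so $\phi^x$ is not isomorphic to a module defined over $\bar K$. If $r\ge3$, the last conclusion holds for every escaping $x$.

Let $e_C$ be the Carlitz exponential and $\tilde\pi$ its period. Put $\Omega=\mathbb C_\infty\setminus K_\infty$ and $u(z)=1/e_C(\tilde\pi z)$. Let $E,g,h\in A[[u]]$ be the quasi-modular forms of [Ge].

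**Corollary 3.** For every $z\in\Omega$, at least three of $u(z),E(z),g(z),h(z)$ are algebraically independent over $K$. The same holds for $u,E(u),g(u),h(u)$ when $v$ is finite, $u\in\mathbb C_v$ and $0<|u|<1$.

**Corollary 4.** Let $z\in\Omega$ be quadratic over $K$. Let $\phi$ be a Drinfeld module over $\bar K$ whose lattice is homothetic to $A+Az$. Then $e_C(\tilde\pi z)$ is transcendental over the field generated by the periods and quasi-periods of $\phi$. In particular, $\tilde\pi$ and $e_C(\tilde\pi z)$ are algebraically independent.

### Previous results

The classical models are the Mahler–Manin theorem [BDGP] and Nesterenko's theorem [Ne]. For Drinfeld modules, the best results I know are the following.

* In rank two, Ably, Denis and Recher [ADR] proved that $u$ and $j$ are not both algebraic. Dion [Di] proved the same for $j$ and $\Delta$.
* For modules defined over $\bar K$, Thiery [Th] proved an analogue of Chudnovsky's theorem, and Chang and Papanikolas [CP] found all relations among periods and quasi-periods. Chen and Gezmiş [CG2] treat modular forms of any rank at CM points. These results do not involve $u$.
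* Denis [De] proved independence results for the Carlitz exponential that are special to characteristic 2.
* Binyamini, Novikov and Saettone [BNS] proved an Ax–Schanuel theorem for $E,g,h$. It concerns functions rather than values.

To my knowledge, Theorem 1 is new for every $r$ and $v$. The case $r=2$, $v=\infty$ was conjectured by Bosser and Pellarin [BP1]. Pellarin [P1] mentions that case as motivation, but he studies orders of vanishing rather than values, and considers neither higher rank nor finite places.

### Method

The key idea comes from [P1]. One deforms quasi-modular forms by Anderson generating functions, obtains a Frobenius difference equation, and twists it many times before setting $t=\theta$. For $r=2$, the entry $\mathbf D_{11}$ is Pellarin's $\mathbf d^{(1)}$. Here the deformation gives integrality, growth bounds at finite places, and control of all Taylor coefficients (§§2–4).

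Two further ingredients are needed. First, we work on the whole escaping set, whose complement has capacity one, in the spirit of the Pólya–Bertrandias criterion. Second, we prove a polynomial multiplicity estimate (§5). The estimates of [P1, BP2] are sharper, but they cover only isobaric polynomials in $E,g,h$. The proof ends with a Jensen inequality, as in [Ne], and a dimension count.

## 2. The escaping set

Let $L=K(\kappa_1,\dots,\kappa_d)$. Let $\Sigma$ be a finite set of places of $L$ containing the place induced by $L\subset\mathbb C_v$, the places above $\infty$, and the poles of the $\kappa_i$. Let $\mathcal O$ be the ring of $\Sigma$-integers. Put $Q=q^d$ and $u=1/x$. The letter $C$ denotes constants that depend only on fixed data and may change from line to line.

Fix $w\in\Sigma$ and choose $R\in|\mathbb C_w^\times|$ with $R>\max(1,|\theta|,|\kappa_i|)$. Then $|\psi_\theta(y)|=|y|^Q$ for $|y|\ge R$, and $|\psi_\theta(y)|<R^Q$ for $|y|<R$. Define
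$$G(x)=\lim_{k\to\infty} Q^{-k}\log^+|\psi_{\theta^k}(x)|,$$
$$U_k=\{x\in\mathbb P^1(\mathbb C_w):|\psi_{\theta^k}(x)|\ge R\}=\{G\ge Q^{-k}\log R\}.$$
The set $U_k$ is the complement of finitely many open discs, so it is a connected affinoid. Write $\|\cdot\|_k$ for its supremum norm. The $U_k$ increase, and their union consists of $\infty$ and the escaping points. On $U_k$ we have $G=Q^{-k}\log|\psi_{\theta^k}|$.

Since $|\psi_\theta(y)|\le R|y|$ for $|y|\le1$, we have $|x|>R^{-k}$ on $U_k$. Also $G(\psi_a(x))=Q^{\deg a}G(x)$ for $a\ne0$. Hence
$$\|1/\psi_a\|_k\le R^k,\qquad \|1/\psi_a\|_k\to0\quad\text{as }\deg a\to\infty.\tag{2}$$

**Lemma 5.** The functions $u$, $g_i$, $D_{ij}$, and the coefficients in $t$ of $\mathbf D_{ij}$, are holomorphic on every $U_k$. Their expansions at $\infty$ lie in $\mathcal O[[u]]$ and do not depend on $w$. The matrix $\mathbf D$ is entire in $t$, and $\|g_i\|_k\le C^{k+1}$.

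*Proof.* The polynomial $\psi_a$ has coefficients in $\mathcal O$ and leading coefficient in $\mathbb F_q^\times$. So $1/\psi_a(x)\in u^{Q^{\deg a}}\mathcal O[[u]]$.

Up to sign, $e_n$ is the elementary symmetric function of degree $q^n-1$ in the $1/\psi_a$. Thus $e_n\in u^{q^n-1}\mathcal O[[u]]$. By (2), it is holomorphic on $U_k$, with $\|e_n\|_k\le R^{k(q^n-1)}$ and $\|e_n\|_k^{1/q^n}\to0$. Comparing coefficients in $e_x\psi_\theta=\phi^x_\theta e_x$ gives $g_i\in\mathcal O[e_1,\dots,e_i]$.

By (1), $b_n\in\mathcal O[t]^d$, and $|b_n(t)|\le C^{q^n}$ on any fixed disc. So the series for $\mathbf D$ converges $u$-adically, and also uniformly on the product of $U_k$ with that disc. ∎

Small translations preserve $U_k$. So the hyperderivatives in $x$ of these functions are also holomorphic, with expansions in $\mathcal O[[u]]$. Since $U_k$ is connected, we obtain the following.

**Transfer principle.** A polynomial identity over $L$ among these functions and their hyperderivatives that holds at one place of $\Sigma$ holds in $L[[u]]$, and therefore at every place of $\Sigma$.

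**Lemma 6.** If $F$ is holomorphic on $U_k$ and vanishes to order at least $M$ at $\infty$, then for $x\in U_k\setminus\{\infty\}$,
$$\log|F(x)|+MG(x)\le\log\|F\|_k+MQ^{-k}\log R .$$

*Proof.* The function $\Phi=F^{Q^k}\psi_{\theta^k}^M$ is holomorphic on $U_k$. The map $\psi_{\theta^k}:U_k\to U_0$ is finite and flat. So the $i$-th elementary symmetric function of the values of $\Phi$ on a fibre is holomorphic on the disc $U_0$. It is bounded by $(\|F\|_k^{Q^k}R^M)^i$ on the circle $|y|=R$, hence on $U_0$. Therefore $|\Phi|\le\|F\|_k^{Q^k}R^M$ on $U_k$. ∎

## 3. The Frobenius equation and growth

We recall standard facts over $\mathbb C_\infty$. A *frame* is a row $\boldsymbol\lambda=(\lambda_1,\dots,\lambda_\ell)$ of $K_\infty$-linearly independent numbers. It spans a lattice with exponential $\exp_{\boldsymbol\lambda}$ and Drinfeld module $\theta+g_1\tau+\dots+g_\ell\tau^\ell$. Write $\mathbf g(\boldsymbol\lambda)=(g_1,\dots,g_\ell)$.

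The Anderson generating functions are
$$s_j(t)=\sum_{n\ge0}\exp_{\boldsymbol\lambda}(\lambda_j/\theta^{n+1})\,t^n .$$
A superscript $(i)$ raises the coefficients of a series in $t$ to the power $q^i$. Put
$$\Psi=(s_j^{(i)})_{1\le i,j\le \ell},\qquad H(\boldsymbol\lambda)=\Psi|_{t=\theta}.$$
We use the following facts; see [P2, §4.2] and [CG1, §§2 and 3.1].

* **(H1)** $\sum_{i=1}^\ell g_is_j^{(i)}=(t-\theta)s_j$. Hence $\Psi^{(1)}=\Theta\Psi$, where $\Theta$ is the companion matrix with ones on the superdiagonal and last row $g_\ell^{-q}(t-\theta^q,-g_1^q,\dots,-g_{\ell-1}^q)$.
* **(H2)** $\mathbf gH=-\boldsymbol\lambda$, since $s_j$ has residue $-\lambda_j$ at $\theta$.
* **(H3)** The Legendre relation gives $(\det H)^{q-1}=(-1)^{\ell-1}\tilde\pi^{q-1}g_\ell^{-q}$.
* **(H4)** For $\gamma\in\mathrm{GL}_\ell(A)$, we have $\mathbf g(\boldsymbol\lambda\gamma)=\mathbf g(\boldsymbol\lambda)$ and $H(\boldsymbol\lambda\gamma)=H(\boldsymbol\lambda)\gamma$. Replacing $\boldsymbol\lambda$ by $c\boldsymbol\lambda$ multiplies $g_i$ by $c^{1-q^i}$ and the $i$-th row of $H$ by $c^{q^i}$.

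On a small polydisc of frames, the norm $a\mapsto|\boldsymbol\lambda a|$ on $K_\infty^\ell$ does not depend on $\boldsymbol\lambda$. So $\mathbf g$ and $y_n=\exp_{\boldsymbol\lambda}(\lambda_j/\theta^{n+1})$ are convergent power series there, with $|y_n|\le Cq^{-n}$. Moreover,
$$s_j^{(i)}(\theta)=\sum_{n\ge0}\theta^ny_n^{q^i}\qquad(i\ge1).\tag{3}$$
Thus $H$ is analytic, and by (3) and (H2),
$$dH=0,\qquad d\mathbf g=-d\boldsymbol\lambda\,H^{-1}.\tag{4}$$

Now let $w\mid\infty$. Fix a basis $\omega=(\omega_1,\dots,\omega_d)$ of the lattice $\Lambda_\psi$ of $\psi$, and write $\Psi_\psi,\Theta_\psi,H_\psi$ for its matrices. If $x=\exp_\psi(z)$ is escaping, then $\phi=\phi^x$ has exponential $e_x\circ\exp_\psi$ and frame $(\omega,z)$.

For $j\le d$ this gives $s_{\phi,j}=\sum_ne_n(x)s_{\psi,j}^{(n)}$. By (1) and (H1), $s_{\psi,j}^{(n)}$ is the $j$-th entry of $b_n\Psi_\psi$ for $n\ge1$. With $J=\binom{I_d}{0}$, we get
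$$\Psi_\phi J=\mathbf D\,\Psi_\psi,\qquad D(x)=H(\omega,z)\,J\,H_\psi^{-1}.\tag{5}$$

Write $g_i'=dg_i/dx$, and let $D_{\hat\imath}$ be $D$ with its $i$-th row removed.

**Lemma 7.** At every place of $\Sigma$,
$$\mathbf D^{(1)}\Theta_\psi=\Theta_\phi\mathbf D,\qquad \mathbf gD=(\kappa_1,\dots,\kappa_d),\qquad (g_i')^{q-1}=-\Delta^q(\det D_{\hat\imath})^{q-1}.$$

*Proof.* By the transfer principle we may take $w\mid\infty$. The first two identities follow from (5), (H1) and (H2).

Since $dx=dz$, (4) shows that $-\mathbf g'$ is the last row of $H(\omega,z)^{-1}$. By Cramer's rule and (5),
$$g_i'=\pm\det D_{\hat\imath}\,\det H_\psi/\det H(\omega,z).$$
Now apply (H3). ∎

From now on, $f=(f_1,\dots,f_m)$ denotes the list
$$u,\qquad g_1,\dots,g_r,\qquad \Delta^2D_{ij}\quad(1\le i,j\le d).$$

**Proposition 8.** For every $w\in\Sigma$ and $k\ge0$, we have $\|f_i\|_k\le C^{k+1}$.

*Proof.* Only $\Delta^2D_{ij}$ remains to be bounded. Take $x\in U_k\setminus\{\infty\}$ and put
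$$\Gamma=\max(1,|\theta|,|g_1(x)|,\dots,|g_r(x)|)\le C^{k+1}.$$

Suppose $w$ is finite. Use the Gauss norm in $t$, extended to fractions. Lemma 7 gives $\|\mathbf D\|^q\le C(\Gamma/|\Delta|)^q\|\mathbf D\|$. Since $|\theta|\le1$ and $q/(q-1)\le2$, we get $|D_{ij}|\le C(\Gamma/|\Delta|)^2$.

Suppose $w\mid\infty$. By (5), it suffices to bound the sum (3) for $i,j\le d$, where $y_n=e_x(\exp_\psi(\omega_j/\theta^{n+1}))$.

By (2), there is $n_0\le C(k+1)$ such that $|y_n|=|\omega_j/\theta^{n+1}|$ for $n\ge n_0$. These terms contribute at most $C$.

If $|y|^{q^d}>\Gamma/|\Delta|$, then $|\phi_\theta(y)|=|\Delta y^{q^r}|>|y|$, so $y$ is not a torsion point of $\phi$. Each $y_n$ is torsion, so $|y_n|^{q^i}\le\Gamma/|\Delta|$. The terms with $n<n_0$ therefore contribute at most $q^{n_0}\Gamma/|\Delta|$. ∎

## 4. Taylor coefficients

Fix an escaping point $x_0\in\mathbb C_v$. Let $\nu$ be the transcendence degree in Theorem 1 at $x_0$.

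Let $B_n\subset\mathbb C_v$ be the $\mathbb F_q$-span of the products of at most $n$ of the numbers
$$\theta,\quad \kappa_i,\quad u,\quad g_i,\quad \Delta^{-1},\quad g_i',\quad D_{ij}\ \ (i\le r,\ j\le d),$$
all evaluated at $x_0$. By Lemma 7, these numbers generate a field of transcendence degree $\nu+1$ over $\mathbb F_q$. The Hilbert function of the ring they generate therefore satisfies
$$\dim_{\mathbb F_q}B_n\le Cn^{\nu+1}\qquad(n\ge1).\tag{6}$$

Put
$$[j]=\theta^{q^j}-\theta,\qquad l_j=[1][2]\cdots[j],\qquad \delta_n=\prod_{j\ge1}l_j^{\lfloor n/(q^j-1)\rfloor}.$$
Then $\delta_n\delta_{n'}$ divides $\delta_{n+n'}$, and $\deg\delta_n\le4n\log_q(n+1)$. Define
$$\mathcal S(a)=\Big\{\sum_{n\ge0} c_n\varepsilon^n\ :\ \delta_nc_n\in B_{a+18n+\deg\delta_n}\text{ for all }n\Big\}.$$
These are $\varepsilon$-adically closed $\mathbb F_q$-spaces, and $B_a\subset\mathcal S(a)$. From the definition and $9q^j\le18(q^j-1)$,
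$$\mathcal S(a)\mathcal S(b)\subset\mathcal S(a+b),\qquad \varepsilon\mathcal S(18)\subset\mathcal S(0),\qquad l_j^{-1}\varepsilon^{q^j-1}\mathcal S(9q^j)\subset\mathcal S(0).\tag{7}$$
In particular, $1+\varepsilon\mathcal S(a)$ is closed under inversion for $a\le18$.

For a function $F$ of $x$, write $\widetilde F=F(x+\exp_\psi\varepsilon)$, a formal series in $\varepsilon$.

**Proposition 9.** At $x=x_0$, we have $\widetilde f_i\in\mathcal S(3)$ for all $i$.

*Proof.* **Step 1: twisting.** Put $\Theta_j=\Theta_\phi^{(j-1)}|_{t=\theta}$ and $\Pi_j=\Theta_j\cdots\Theta_1$, with $\Pi_0=I$. Define
$$Z_j=\Pi_j^{-1}(\widetilde\Theta_j-\Theta_j)\Pi_{j-1}.$$
Then $\Pi_j^{-1}\widetilde\Pi_j=(I+Z_j)\cdots(I+Z_1)$. Put
$$\xi_0=\widetilde\Delta^{-1}-\Delta^{-1},\qquad \xi_i=\widetilde g_i/\widetilde\Delta-g_i/\Delta\quad(1\le i\le d).$$
The matrix $\widetilde\Theta_j-\Theta_j$ is zero outside its last row, which is $-([j]\xi_0^{q^j},\xi_1^{q^j},\dots,\xi_d^{q^j})$. So $V=\lim_j\Pi_j^{-1}\widetilde\Pi_j$ exists $\varepsilon$-adically. We claim that
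$$\widetilde{\mathbf g}=(\mathbf g+\varepsilon\mathbf g')V,\qquad V\widetilde D=D.\tag{8}$$

Each coefficient in $\varepsilon$ of (8) is a polynomial identity once powers of $\Delta$ are cleared. So we may prove it at an infinite place.

There, with $H=H(\omega,z)$, we have $\Pi_jH=\Psi_\phi^{(j)}|_{t=\theta}$. By (3), this matrix is unchanged modulo $\varepsilon^{q^{j+1}}$ when $z$ is replaced by $z+\varepsilon$. Hence $V=H\widetilde H^{-1}$, and the second identity follows from (5). By (H2) and (4),
$$\widetilde{\mathbf g}\widetilde H=-(\omega,z+\varepsilon)=(\mathbf g+\varepsilon\mathbf g')H,$$
which gives the first.

**Step 2: sizes.** Now take $x=x_0$. The entries of $\Theta_j$ lie in $B_{2q^j}$. The matrix $\Theta_j^{-1}$ has first row $-[j]^{-1}(g_1^{q^j},\dots,g_r^{q^j})$, ones on the subdiagonal, and zeros elsewhere. Thus $\Pi_{j-1}$ and $l_j\Pi_j^{-1}$ have entries in $B_{2q^j}$, and
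$$\text{the entries of }Z_j\text{ lie in }\ \sum_i l_j^{-1}B_{5q^j}\,\xi_i^{q^j}.\tag{9}$$

Suppose that all $\xi_i$ lie in $\varepsilon\mathcal S(4)$ modulo $\varepsilon^n$. This is true for $n=1$. The following then hold modulo $\varepsilon^{qn}$.

1. By (7) and (9), the entries of each $Z_j$ lie in $\varepsilon\mathcal S(0)$. So do those of $V-I$.
2. By (8), $\widetilde g_i-g_i\in\varepsilon\mathcal S(1)$.
3. Hence $\widetilde\Delta/\Delta$ and its inverse lie in $1+\varepsilon\mathcal S(2)$.
4. Hence $\xi_0\in\varepsilon\mathcal S(3)$, and $\xi_i=(\widetilde g_i-g_i)\widetilde\Delta^{-1}+g_i\xi_0\in\varepsilon\mathcal S(4)$.

By induction, all four statements hold exactly. Therefore $V^{-1}$ has entries in $\mathcal S(0)$, and $\widetilde g_i,\widetilde D_{ij}\in\mathcal S(1)$.

**Step 3: the function $u$.** Write $\exp_\psi\varepsilon=\sum\alpha_j\varepsilon^{q^j}$. Then $\alpha_0=1$ and $[j]\alpha_j=\sum_i\kappa_i\alpha_{j-i}^{q^i}$.

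Put $\mathfrak d_j=\prod_{i=1}^j[i]^{q^{j-i}}$. Induction gives $\mathfrak d_j\alpha_j\in B_{\deg\mathfrak d_j}$. Since $q^{j-i}(q^i-1)\le q^j-1$, the polynomial $\mathfrak d_j$ divides $\delta_{q^j-1}$. So $\exp_\psi\varepsilon\in\varepsilon\mathcal S(0)$, and
$$\widetilde u=u(1+u\exp_\psi\varepsilon)^{-1}\in\mathcal S(1).\qquad∎$$

## 5. A multiplicity estimate

**Proposition 10.** Fix an embedding $L\subset\mathbb C_\infty$. Let $P\in\mathbb C_\infty[X_1,\dots,X_m]$ be nonzero, of degree at most $N$, where $N\ge2$. Then $P(f)\neq0$, and
$$\operatorname{ord}_{u=0}P(f)\le CN^{4rd+1}\log N .$$

We find a point where $P(f)$ is not too small, and then apply Lemma 6. Bounding a multiplicity through a lower bound for values is in the spirit of Philippon [Ph].

Let $O=\mathbb F_q[[1/\theta]]$. For a nonzero series $p=\sum c_\alpha X^\alpha$ over $\mathbb C_\infty$ in $s$ variables, with $c_\alpha\to0$, put $\|p\|=\max|c_\alpha|$. Let $\mu(p)$ be the largest total degree of a term with $|c_\alpha|=\|p\|$.

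**Lemma 11.** If $\mu(p)<q^k$, there is $a\in O^s$ such that $|p(X)|\ge q^{-\mu(p)}\|p\|$ for all $X\in\mathbb C_\infty^s$ with $|X-a|\le q^{-k}$.

*Proof.* We use induction on $k$. If $k=0$, then $|p(X)|=\|p\|$ on the unit polydisc.

Let $k\ge1$ and normalise $\|p\|=1$. The reduction $\bar p$ is a nonzero polynomial of degree $\mu=\mu(p)$. The Schwartz–Zippel lemma with multiplicities [DKSS] says that its multiplicities at the points of $\mathbb F_q^s$ sum to at most $\mu q^{s-1}$. So some $a_0\in\mathbb F_q^s$ has multiplicity $e\le\mu/q$.

Put $p_1(X)=p(a_0+X/\theta)$. Then $\|p_1\|\ge q^{-e}$, while its terms of degree greater than $e$ have norm at most $q^{-e-1}$. Thus $\mu(p_1)\le e<q^{k-1}$. Apply the induction hypothesis to $p_1$ and use $2e\le\mu$. ∎

The next lemma is an elementary, effective form of the density of expanding horospheres.

**Lemma 12.** Let $k\ge1$. Let $\rho_0\in\mathrm{Mat}_r(O)$ satisfy $\rho_0\equiv I\bmod\theta^{-1}O$, and let $\beta_0\in O^d$ be a column. There is $\gamma\in\mathrm{GL}_r(A)$ with
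$$\theta^{-4k}\gamma\equiv\rho_0\begin{pmatrix}I_d&\beta_0\\0&0\end{pmatrix}\pmod{\theta^{-k}O}.$$

*Proof.* Call a matrix over $O$ *liftable* if it is congruent modulo $\theta^{-k}O$ to an element of $\theta^{-k}\mathrm{GL}_r(A)$. Transposes of liftable matrices are liftable.

Write the upper left $d\times d$ block of $\rho_0$ as $S_1S_2$, with $S_1$ lower and $S_2$ upper triangular over $O$. For a suitable row $\beta'\in O^d$, the target matrix equals
$$\begin{pmatrix}I_d&\ast\\ \beta'&\ast\end{pmatrix}\begin{pmatrix}S_1&0\\0&0\end{pmatrix}\begin{pmatrix}S_2&0\\0&0\end{pmatrix}\begin{pmatrix}I_d&\beta_0\\ \ast&\ast\end{pmatrix},$$
whatever the starred entries are. It suffices to make each factor liftable. By transposition, we need only treat the first and third. We may truncate $\beta'$ and $S_2$ to polynomials in $1/\theta$ of degree less than $k$.

For the third factor, add $\theta^kS_2$ to the block of $I_r$ in rows $1,\dots,d$ and columns $2,\dots,r$. The result is unipotent over $A$. Moving its first column to the last place gives the required element of $\mathrm{GL}_r(A)$.

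For the first factor, let $N_0$ be the $d\times d$ matrix with ones on the superdiagonal and zeros elsewhere. Put
$$W=\begin{pmatrix}\theta^kI_d+N_0\\ \theta^k\beta'+(1,0,\dots,0)\end{pmatrix}\in\mathrm{Mat}_{r\times d}(A).$$
Its top minor is $\theta^{kd}$, and it has rank $d$ modulo $\theta$. So its maximal minors are coprime, and it extends to a matrix $(W\ c)\in\mathrm{GL}_r(A)$.

Write $c=W\eta+(0,\dots,0,y)^{\mathsf T}$ over $K_\infty$. Taking determinants gives $|y|=q^{-kd}$. After subtracting an element of $WA^d$ from $c$, we may assume $|\eta|\le1$. Then $\theta^{-k}c\in O^r$, and we take this as the starred column. ∎

*Proof of Proposition 10.* A superscript $\circ$ denotes the first $d$ rows of a matrix.

**Step 1: a submersion.** Fix $z_0\notin K_\infty\Lambda_\psi$ and put $\boldsymbol\lambda_0=(\omega,z_0)$. For $(\zeta,\rho)\in\mathbb C_\infty\times\mathrm{Mat}_r(\mathbb C_\infty)$ near $(0,I)$, define
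$$\Xi(\zeta,\rho)=\Big(\exp_\psi(\zeta\omega_1),\ \ \mathbf g(\boldsymbol\lambda_0\rho^{-1}),\ \ H^\circ(\boldsymbol\lambda_0\rho^{-1})\,\rho JH_\psi^{-1}\Big)\in\mathbb C_\infty^m .$$
By (4), its differential at $(0,I)$ is
$$(\zeta,Z)\longmapsto\big(\zeta\omega_1,\ \boldsymbol\lambda_0ZH^{-1},\ H^\circ ZJH_\psi^{-1}\big),\qquad H=H(\boldsymbol\lambda_0).$$
By (H2) and $g_r\ne0$, the rows of $H^\circ$ together with $\boldsymbol\lambda_0$ form a basis. So the differential is surjective.

Use the coordinates $X=\theta^{a}((\zeta,\rho)-(0,I))$, where $a\ge1$ is fixed so that $\Xi$ converges for $|X|\le q$. By the implicit function theorem, the image of $|X|\le1$ contains a fixed polydisc.

Let $P_2$ be any nonzero polynomial of degree at most $4N$, and put $p=P_2\circ\Xi$. Then
$$\|p\|\ge C^{-N}\|P_2\|,\qquad q^{\mu(p)}\|p\|\le\sup_{|X|\le q}|p|\le C^N\|P_2\|.$$
So $\mu(p)\le CN$. By Lemma 11, there are $\zeta_0\in O$ and $\rho_0\in\mathrm{Mat}_r(O)$, with $\rho_0\equiv I\bmod\theta^{-1}O$, such that
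$$|P_2(\Xi(\zeta,\rho))|\ge C^{-N}\|P_2\|\quad\text{whenever}\quad|(\zeta,\rho)-(\zeta_0,\rho_0)|\le\frac1{C_1N}.\tag{10}$$
The constants $C$ and $C_1$ do not depend on $P_2$.

**Step 2: rescaling.** Let $k\ge1$ be minimal with
$$q^{-k}\max_i\big(|\omega_i/\omega_1|,\ |z_0/\omega_1|\big)\le1/(C_1N),$$
and put $n=4k$. Then $q^k\le CN$.

Normalise $\|P\|=1$ and put $F=P(f)$. We can write $x^NF=P_1(x,g_i,D_{ij})$ with $\deg P_1\le4N$ and $\|P_1\|=1$. Apply Step 1 to
$$P_2(X,X_i,X_{ij})=P_1\big(X,\ \theta^{n(q^i-1)}X_i,\ \theta^{n(1-q^i)}X_{ij}\big),$$
which satisfies $\log\|P_2\|\ge-CN\log N$. We obtain $(\zeta_0,\rho_0)$.

**Step 3: a point on the curve.** Apply Lemma 12 with $\beta_0=(\zeta_0,0,\dots,0)^{\mathsf T}$, and put $Y=\theta^{-n}\gamma$. Let $\rho$ be $\rho_0$ with its first $d$ columns replaced by those of $Y$. Then
$$\rho^{-1}Y=\begin{pmatrix}I_d&\beta\\0&y\end{pmatrix},$$
where $\rho\equiv\rho_0$ and $\beta\equiv\beta_0$ modulo $\theta^{-k}O$, and $|y|=|\det Y|=q^{-rn}$.

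Put $z=\omega\beta+yz_0$, $x=\exp_\psi z$ and $\zeta=z/\omega_1$. By the choice of $k$, the point $(\zeta,\rho)$ lies in the polydisc of (10).

Every number of absolute value less than $R$ has a preimage under $\exp_\psi$ of absolute value at most $C$. On the other hand,
$$\operatorname{dist}(\theta^jz,K_\infty\Lambda_\psi)=q^{j-rn}\operatorname{dist}(z_0,K_\infty\Lambda_\psi).$$
Hence $x\in U_j$ for some $j\le rn+C$. In particular $x$ is escaping.

We have $(\omega,z)=\theta^{-n}\boldsymbol\lambda_0\rho^{-1}\gamma$ and $\gamma J=\theta^n\rho J$. By (H4) and (5),
$$x^NF(x)=P_2(\Xi(\zeta,\rho)).$$
Since $|x|\le C$, (10) gives $\log|F(x)|\ge-CN\log N$. In particular $F\ne0$.

**Step 4: conclusion.** Let $M=\operatorname{ord}_{u=0}F$. Lemma 6 on $U_{j+1}$, together with Proposition 8, gives
$$M(Q^{-j}-Q^{-j-1})\log R\le\log\|F\|_{j+1}-\log|F(x)|\le CN\log N .$$
Finally, $Q^j\le Cq^{4rdk}\le CN^{4rd}$. ∎

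## 6. Proof of Theorem 1

Keep $x_0$ and $\nu$ from §4. For $N\ge2$, let $\mathcal V_N\subset\mathcal O[[u]]$ be the space of series $P(\theta,f_1,\dots,f_m)$, where $P$ has coefficients in $\mathbb F_q$ and total degree at most $N$. By Proposition 10,
$$\dim_{\mathbb F_q}\mathcal V_N=\binom{N+m+1}{m+1}.$$

**Proposition 13.** Every nonzero $F\in\mathcal V_N$ vanishes at $x_0$ to order less than $CN\log N$.

*Proof.* Fix $k_0$ such that $y_0=\psi_{\theta^{k_0}}(x_0)$ satisfies $|y_0|>R$ at $v$.

Write $F=cu^M+\cdots$ with $0\ne c\in\mathcal O$. Let $k\ge k_0$ be minimal with $Q^k\ge M$. By Proposition 10, $k\le C\log N$. At every $w\in\Sigma$, Lemma 6 and Proposition 8 give
$$\log|F(x)|_w+MG(x)\le CN\log N\qquad(x\in U_k\setminus\{\infty\}).\tag{11}$$
Letting $x\to\infty$ gives $\log|c|_w\le CN\log N$. Since $c$ is integral outside $\Sigma$, the product formula gives
$$\log|c|_v\ge-CN\log N.\tag{12}$$

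At the place $v$, consider
$$\mathcal N(y)=y^M\prod_{\psi_{\theta^{k_0}}(x)=y}F(x).$$
This function is holomorphic on the disc $U_0$, and $\mathcal N(\infty)=c^{Q^{k_0}}$. Summing (11) over a fibre gives $\log\|\mathcal N\|_0\le CN\log N$.

Suppose $F$ vanishes to order $T$ at $x_0$. Since $\psi_{\theta^{k_0}}$ has nonzero derivative, $(1/y-1/y_0)^T$ divides $\mathcal N$. The norm on the disc $U_0$ is multiplicative, so
$$|c|_v^{Q^{k_0}}\le(R/|y_0|)^T\|\mathcal N\|_0 .$$
With (12), this gives $T\le CN\log N$. ∎

Put $T=\lceil CN\log N\rceil$, with $C$ as in Proposition 13. The $\mathbb F_q$-linear map
$$F\longmapsto F(x_0+\exp_\psi\varepsilon)\bmod\varepsilon^T$$
is then injective on $\mathcal V_N$. By Proposition 9 and (7), its image lies in $\mathcal S(3N)\bmod\varepsilon^T$. By (6),
$$\binom{N+m+1}{m+1}\le T\cdot\dim B_{3N+18T+\deg\delta_T}\le CN\log N\,(N\log^2N)^{\nu+1}.$$
Letting $N\to\infty$ gives $m+1\le\nu+2$. Thus $\nu\ge m-1=r^2-r+1$. ∎

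## 7. Proofs of the corollaries

*Corollary 2.* Remove the $d^2$ numbers $D_{ij}$ from the list in Theorem 1. This gives
$$\operatorname{trdeg}_KK(x,g_1(x),\dots,g_r(x))\ge r,$$
and the independence statement follows. If $\phi^x=c^{-1}\phi c$ with $\phi$ defined over $\bar K$, then all $g_i(x)$ lie in $\bar K(c)$. The transcendence degree is then at most $2$, and at most $1$ if $x\in\bar K$. This is impossible in the stated cases. ∎

*Corollary 3.* Let $\psi$ be the Carlitz module and $x=1/u$. At $\infty$, the lattice of $\phi^x$ is $\tilde\pi(A+Az)$. By [Ge], we have $g_1=g$, $\Delta=-h^{q-1}$ and $E=\Delta'/\Delta$. Lemma 7 gives $E^{q-1}=-\Delta D_{11}^{q-1}$.

These are identities of $u$-expansions. So at every place, $K(u,E,g,h)$ and $K(x,g_1,g_2,D_{11})$ have the same algebraic closure. The point $x$ is escaping when $z\in\Omega$, and also when $v$ is finite and $0<|u|<1$. Theorem 1 with $r=2$ applies. ∎

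*Corollary 4.* Let $\varpi(A+Az)$ be the lattice of $\phi$. Let $\mathcal P$ be the field generated over $\bar K$ by its periods and quasi-periods.

By [CP, Theorem 1.2.2], a module over $\bar K$ of rank $\ell$, with endomorphism ring of rank $s$, has a period field of transcendence degree $\ell^2/s$. So $\mathcal P$ has transcendence degree $2$. It contains $\varpi$, and it contains $\tilde\pi$ by (H3).

Let $\psi$ be the Carlitz module and $x=e_C(\tilde\pi z)$. Then $H_\psi=-\tilde\pi$. By (H4) and (5), the numbers $g_1(x),g_2(x),D_{11}(x)$ lie in $\mathcal P$. By Theorem 1, $x$ is transcendental over $\mathcal P$. Since $\tilde\pi$ is transcendental [Wa], the last assertion follows. ∎
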